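\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ww}{\mathbf w}
\newcommand{\vv}{\mathbf v}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Joint edge limits of arbitrarily perturbed\\ Gaussian and Wishart matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bloemendal and Vir\'ag found the joint limit of the top eigenvalues of a Gaussian or Wishart matrix as a near-critical perturbation ranges over a subspace of fixed dimension. We remove all assumptions on the perturbations: they may have any rank and any size, and need not commute. In the real, complex and quaternion cases we give a necessary and sufficient condition for joint convergence of the edge eigenvalues and eigenvector overlaps. The limit laws are classified by explicit traces of deterministic matrices, and their cumulants are convergent sums over ribbon graphs. We deduce an exact criterion for two perturbations to produce independent edges. We also show that the multivariate stochastic Airy operator of rank $r$ describes the $n\times n$ spiked Gaussian ensembles precisely when $r=o(n^{1/3})$, with a corresponding threshold for Wishart matrices.
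\end{abstract}

\section{Introduction}

In the spiked model of Johnstone (2001), the top eigenvalues of a sample covariance matrix respond to a finite rank change in the population covariance only when the change reaches a threshold. Baik, Ben Arous and P\'ech\'e (2005) found the threshold for complex Gaussian data and computed the laws that appear in a window around it. P\'ech\'e (2006) did the same for additive perturbations of the Gaussian unitary ensemble.

Bloemendal and Vir\'ag (2016) (hereafter \emph{BV}) settled the real, complex and quaternion cases together. Their theorem gives more than a limit for each spike. One noise matrix is subjected to all near-critical perturbations in a subspace of fixed dimension $r$, and the resulting spectra converge \emph{jointly} to those of one random Schr\"odinger operator under different boundary conditions.

For fixed rank, Bykhovskaya, Gorin and Sodin (2025), Bao, Wang and Zhu (2026) and Landon and Stojimirovic (2026) have since given new descriptions of the limit, of the eigenvectors and of the joint law of successive minors. For a \emph{single} perturbation of large rank, Tracy--Widom limits are known under regularity assumptions [El Karoui (2007), Lee and Schnelli (2015, 2016)]. In the complex case there are also results for slowly growing rank [Bertola et al.\ (2012)] and Airy kernels with many parameters [Borodin and P\'ech\'e (2008), Dimitrov (2024)]. Less is known about \emph{several} perturbations of large rank. Sodin (2015) found the joint edge limit for corners of a time-dependent Wigner matrix, and Bao et al.\ (2025) studied decorrelation along the minor process. Cipolloni et al.\ (2024) bounded the bulk eigenvector overlaps for two deformations of a Wigner matrix.

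In this paper we solve the joint problem of BV with no hypothesis on the perturbations. We determine exactly when a joint limit exists and when two limits coincide, and we give a formula for the limit. The critical window of BV, regular edges of full rank deformations, and Gaussian outliers are all special cases.

The proof uses the moment method at the edge [Soshnikov (1999)]. We reduce Wick diagrams to skeletons by removing trees and vertices of degree two, as in Okounkov (2000), Feldheim and Sodin (2010) and, for finite rank deformations, Liu and Zou (2025). The resulting weights are noncommutative relatives of those of Kontsevich (1992). There are two new ingredients. One is a bound on these weights that holds for every perturbation, with absolute constants. The other is an inversion of the expansion, which recovers the parameters from the limit law.

We now set up notation. Let $\F=\R,\mathbb C,\mathbb H$ and $\beta=1,2,4$, respectively. A standard $\F$ Gaussian is centered and isotropic with $\E|g|^2=1$. We write $\tr$ for the trace, taking the real part if $\F=\mathbb H$. Quaternion matrices are identified with complex matrices of twice the size, $\tr$ being half the complex trace. We write $\|Y\|_k=(\tr|Y|^k)^{1/k}$, and $\|Y\|$ for the operator norm. With $i$ in a fixed finite set, the two models are
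\[
\text{(G)}\quad S_i=A+P_i,\qquad\qquad \text{(W)}\quad S_i=X^\dagger\Sigma_iX .
\]
Here $A$ is an $n\times n$ GO/U/SE matrix, with standard $\F$ Gaussians off the diagonal and $N(0,2/\beta)$ entries on it, and $X$ is a $p\times n$ matrix of independent standard $\F$ Gaussians. The deterministic matrices $P_i=P_i^\dagger$ and $\Sigma_i\ge0$, $\Sigma_i\ne0$, are arbitrary. We consider sequences of such models with $\beta$ fixed. The only standing assumption is that $n\to\infty$ in case (W).

For $\omega$ above the spectrum of $P_i$, respectively $n\Sigma_i$, put
\begin{align*}
\text{(G)}\quad &M_i(\omega)=(\omega-P_i)^{-1},&Z_i(\omega)&=\omega+\tr M_i(\omega),\\
\text{(W)}\quad &M_i(\omega)=\sqrt n\,\Sigma_i(\omega-n\Sigma_i)^{-1},&Z_i(\omega)&=\omega+n^{-1/2}\omega\tr M_i(\omega).
\end{align*}
In both cases $Z_i'=1-\tr M_i^2$, so $Z_i$ is convex with a unique minimizer $\omega_i$. Set $E_i=Z_i(\omega_i)$ and
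\begin{align*}
\text{(G)}\quad &Q_i=M_i(\omega_i),&\tau_i&=\|Q_i\|_3,&\sigma_i&=\tau_i,\\
\text{(W)}\quad &Q_i=M_i(\omega_i)\oplus n^{-1/2}I_n,&\tau_i&=\|Q_i\|_3,&\sigma_i&=n^{-1/2}\omega_i\tau_i .
\end{align*}
We study the matrices $H_i=(S_i-E_i)/\sigma_i$, with eigenvalues $\lambda_1(H_i)\ge\lambda_2(H_i)\ge\cdots$. Say that a sequence of models \emph{converges at the edge} if the variables
\begin{equation}\label{obs}
\tr g_1(H_{i_1})\cdots g_k(H_{i_k}),\qquad k\ge1,\quad g_1,\dots,g_k\in C_c(\R),
\end{equation}
converge jointly in law. For $k=1$ these describe the eigenvalue point processes. For $k=2$ they describe the squared overlaps of the eigenvectors of two different matrices, and for larger $k$ the cyclic products of overlaps.

Let $T_i=Q_i/\tau_i$. The parameters of the limit are
\begin{equation}\label{param}
t_w=\tr T_{i_1}\cdots T_{i_k},\qquad d_{ij}=\frac{\|Q_i-Q_j\|_2^2}{2\tau_i\tau_j},\qquad \rho_{ij}=\frac{t_{iij}}{1+d_{ij}},
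\end{equation}
where $w=i_1\cdots i_k$ is a word of length $k\ge3$. By H\"older's inequality $|t_w|\le1$ and $0\le\rho_{ij}\le1$. If the $\rho_{ij}$ converge, call $i$ and $j$ \emph{linked} when $\lim\rho_{ij}>0$. Call a word linked when each letter is linked to the next, cyclically.

\begin{theorem}\label{t.main}
A sequence of models converges at the edge if and only if
\begin{enumerate}
\item[(a)] $\rho_{ij}$ converges for all $i,j$, and
\item[(b)] $t_w$ converges for every linked word $w$ of length at least $3$.
\end{enumerate}
Two such sequences, each of either type, have the same limit law if and only if their limits in {\rm(a)} and {\rm(b)} agree. Under {\rm(a)} and {\rm(b)}, the eigenvalues $\lambda_k(H_i)$ converge in law in $[-\infty,\infty)$, jointly in $k$ and $i$, and the limit of each $\lambda_1(H_i)$ is finite.
\end{theorem}

In particular, every sequence of models has a subsequence that converges at the edge. Theorem~\ref{t.limit} gives the limit law explicitly, and Proposition~\ref{p.points} says how many eigenvalues stay finite.

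\begin{theorem}\label{t.indep}
For a sequence that converges at the edge, the following are equivalent:
\begin{enumerate}
\item[(i)] $\rho_{ij}\to0$;
\item[(ii)] the limiting point processes of $H_i$ and $H_j$ are independent;
\item[(iii)] the edge eigenvectors of $H_i$ and $H_j$ become orthogonal, meaning that $\tr g(H_i)h(H_j)\to0$ in probability for all $g,h\in C_c(\R)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Take $\|P_1\|,\|P_2\|\le\sqrt n/4$ and $\tr P_1=\tr P_2$ in (G). Then $2/3\le\sqrt nQ_i\le2$, so $\tau_i\asymp n^{-1/6}$ and $t_{112}\asymp1$. We have $Q_1-Q_2=Q_1(P_1-P_2-\omega_1+\omega_2)Q_2$, and $\tr(Q_1+Q_2)(Q_1-Q_2)=0$ gives $\sqrt n|\omega_1-\omega_2|\le C\|P_1-P_2\|_2$. Hence $d_{12}\asymp n^{-5/3}\tr(P_1-P_2)^2$. The two edges become independent exactly when this quantity diverges, however slowly.
\end{remark}

We return to the setting of BV. Put $m=n^{1/3}$ in (G) and $m=(n^{-1/2}+p^{-1/2})^{-2/3}$ in (W). Given a self-adjoint $r\times r$ matrix $W$, take
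\begin{equation}\label{spike}
P=\sqrt n\,(1-W/m)\oplus0_{n-r},\qquad \Sigma=\bigl(1+\sqrt{p/n}\,(1-W/m)\bigr)\oplus I_{p-r},
\end{equation}
where in (W) we allow only those $W$ with $\Sigma\ge0$. Let $\mu_k(W)$ denote
\begin{equation}\label{units}
n^{1/6}\bigl(\lambda_k(S)-2\sqrt n\bigr),\qquad\text{respectively}\qquad \frac{m^2}{\sqrt{np}}\bigl(\lambda_k(S)-(\sqrt n+\sqrt p)^2\bigr).
\end{equation}
The \emph{multivariate stochastic Airy operator} is $-d^2/dx^2+\sqrt2B'_x+rx$ on $L^2(\R_+,\F^r)$, where $B'$ is standard GO/U/SE white noise. Let $\Lambda_0(W)\le\Lambda_1(W)\le\cdots$ be its eigenvalues under the boundary condition $f'(0)=Wf(0)$. Theorems 1.2 and 1.3 of BV state that, for fixed $r$ and $m\to\infty$,
\begin{equation}\label{BV}
\mu_k(W)\Rightarrow-\Lambda_{k-1}(W)\quad\text{jointly over finitely many $k$ and $W$.}
\end{equation}

\begin{theorem}\label{t.rank}
Let $m\to\infty$, let $r$ vary with the dimensions, and fix $b\ge0$ and $\ell\ge1$.
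\begin{enumerate}
\item[(i)] If $r=o(m)$, the L\'evy--Prokhorov distance between the laws of $(\mu_k(W_i))_{i,k\le\ell}$ and $(-\Lambda_{k-1}(W_i))_{i,k\le\ell}$ tends to zero, uniformly over $W_1,\dots,W_\ell\ge-b$.
\item[(ii)] If $r/m\not\to0$, this fails, even for $\ell=1$.
\end{enumerate}
Moreover, every joint eigenvalue limit in Theorem~\ref{t.main} is a limit in law of spectra $(-\Lambda_{k-1}(W_i))_{i,k}$, for suitable sequences of $r$ and $W_i$ and an affine rescaling for each $i$.
\end{theorem}

Sections \ref{s.exp}--\ref{s.conv} prove Theorems \ref{t.main} and \ref{t.indep}. Section~\ref{s.airy} proves Theorem~\ref{t.rank} and is the only place where \eqref{BV} is used. Like BV, we treat only Gaussian entries and classical $\beta$. The general limit is described by its cumulants and as a limit of BV spectra; we do not construct a differential operator for it.

\section{A diagram expansion for arbitrary perturbations}\label{s.exp}

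This section gives an exact formula for the cumulants of a finite model, with a bound on its terms that does not depend on the perturbations.

\subsection{Edge coordinates}

Fix an index $i$ and drop it, writing $\omega_*$ for $\omega_i$. Put $\eps=0$ in (G) and $\eps=n^{-1/2}/\tau$ in (W). In the latter case $\tau^3\ge n^{-1/2}$, so $\eps\le n^{-1/3}$. Let $B=M(\omega_*)/\tau$, so that $T=B$ or $T=B\oplus\eps I_n$. Then $\tr B^2=\tau^{-2}$, which equals $n\eps^2$ in (W), and $\tr B^2(B+\eps)=\tr T^3=1$.

Define $u$ by $\omega=\omega_*+\sigma u/\tau^2$. In (W) this reads $\omega=\omega_*(1+\eps u)$. Write
\[
\psi(u)=\frac{Z(\omega)-E}{\sigma},\qquad \tilde u=\frac u{1+\eps u},\qquad Y[u]=Y(1+uY)^{-1}.
\]
Substitution gives
\begin{equation}\label{Bu}
B(u):=\frac{M(\omega)}\tau=\frac{B}{1+u(B+\eps)}=\frac{B[\tilde u]}{1+\eps u},\qquad \psi'(u)=\tr\bigl(B^2-B(u)^2\bigr).
\end{equation}
For $u\ge0$ it follows that $0<\psi''\le2$. Since $B+\eps\le2$, also $\psi'(u)\ge u/(1+2u)$. Thus $\psi$ is a convex bijection of $[0,\infty)$, and
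\begin{equation}\label{psi}
\sqrt x\le u\le4x,\qquad u\psi'(u)\ge x,\qquad \psi'(u)\ge\tfrac13\qquad\text{whenever }x=\psi(u)\ge1 .
\end{equation}

\subsection{Diagrams}

A \emph{multiword} $\ww=(w_1;\dots;w_\ell)$ is a list of nonempty words in the indices. The positions of its letters are called \emph{slots}, and their number is $s$. A slot $a$ has an index $i(a)$, and we abbreviate $H_{i(a)}$ to $H_a$, and similarly for other quantities. Given functions $f_a$, let
\[
\mathcal K(\ww;f)=\text{the joint cumulant of the variables }\ \tr\prod_{a\in w_l}f_a(H_a),\quad l=1,\dots,\ell .
\]

Draw each word as an oriented circle, cut by \emph{marks} into one arc per slot. A \emph{diagram} $\Delta$ on $\ww$ is a finite set of chords with distinct endpoints inside the arcs, each declared straight or twisted. Only the order of the endpoints matters. The marks and endpoints cut the circles into \emph{corners}. Cut the circles at the two ends of each chord and reconnect them across the chord, respecting orientation for a straight chord and reversing it for a twisted one. The new circles are the \emph{vertices} of $\Delta$, and their number is $\nu(\Delta)$. The \emph{degree} of a vertex is its number of corners. Reading the indices of the corners around the vertices gives a new multiword $\ww^\Delta$. Starting points, and directions when twisted chords are present, may be chosen arbitrarily.

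Equivalently, $\Delta$ is a ribbon graph whose faces are the original circles. It has one edge for each chord and one pendant edge, or \emph{leg}, for each mark. Legs count as edges, but their tips do not count as vertices. Each slot is a walk from a tip to a tip that alternates between sides of edges and corners, so it has one more side than it has corners. Put
\[
c(\Delta)=1,\qquad \mathbf 1\{\text{no chord is twisted}\},\qquad (-2)^{\nu(\Delta)-|\Delta|-\ell}
\]
for $\beta=1,2,4$, respectively, where $|\Delta|$ is the number of chords.

Wick's formula takes the following form. Place copies of $A$ at given points of the circles and deterministic self-adjoint matrices on the corners. The expected product of the traces around the circles is a sum over the diagrams with these endpoints. The term of $\Delta$ is $c(\Delta)$ times the product of the traces around its vertices. This follows by removing one chord at a time, using
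\begin{gather*}
\E\tr(AYAY')=\tr Y\tr Y'+(2/\beta-1)\tr Y^\dagger Y',\\
\E\tr(AY)\tr(AY')=\begin{cases}\tr YY',&\beta=2,\\ \beta^{-1}(\tr YY'+\tr Y^\dagger Y'),&\beta=1,4.\end{cases}
\end{gather*}
For the quaternion case see also Mulase and Waldron (2003) and Bryc and Pierce (2009). The same formula holds for $X$, with straight chords joining $X$ to $X^\dagger$ and twisted chords joining equal factors. The terms factor over connected components, so cumulants are sums over connected diagrams.

Call $\Delta$ \emph{reduced} if it is connected and all degrees are at least $3$. Its \emph{excess} is $q=\sum_v(\deg v-2)\ge1$. Then
\begin{equation}\label{size}
\nu(\Delta)\le q,\qquad 2|\Delta|+s=q+2\nu(\Delta)\le3q .
\end{equation}

\begin{lemma}\label{l.count}
There are at most $s^s(Cq)^{q/2}$ reduced diagrams of excess $q$ on $\ww$, where $C$ is absolute.
\end{lemma}

\begin{proof}
Choose a spanning tree and cut the other $k=|\Delta|-\nu+1\le(q+1)/2$ chords in half. This gives a plane tree with at most $3q$ edges, rooted at the first leg. There are at most $C^q$ choices for the tree and for which of its pendant edges are legs. There are at most $(4k)^k$ ways to pair and twist the half-edges. Finally, there are at most $(2s)^\ell$ ways to choose the first leg and the direction of each word. These data determine $\Delta$.
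\end{proof}

\subsection{Summing trees and paths}

Give each slot a variable $z_a=E_a+\sigma_a\zeta_a$ and take $f_a(H_a)=(\zeta_a-H_a)^{-1}=\sigma_a(z_a-S_a)^{-1}$, regarded as a formal power series in $1/z_a$. Let $\omega=z_a+O(1)$ be the formal solution of $Z_a(\omega)=z_a$. Let $u_a$ and $M_a$ be the corresponding values of $u$ and $M$, so that $\psi_a(u_a)=\zeta_a$. For an edge $e$ whose sides lie in slots $a,b$, put
\[
y_e=y_{ab}=\tr M_aM_b,\qquad D_e=D_{ab}=\frac{1-y_{ab}}{\tau_a\tau_b}.
\]
The weight of a reduced diagram is
\begin{equation}\label{weight}
F_\Delta=\prod_a\frac1{1+\eps_au_a}\prod_e\frac1{D_e}\ \sum\ \prod_{v\text{ black}}\Bigl(\tr\prod_{a\in v}B_a(u_a)\Bigr)\prod_{v\text{ white}}\Bigl(n\prod_{a\in v}\eps_a\Bigr)\prod_{e\text{ white}}y_e .
\end{equation}
The sum is over all colourings of the vertices in black and white. The products over $a\in v$ run over the corners of $v$ in order. An edge is white if both its ends are white, and tips count as black. In (G) only the all-black colouring contributes. We also need the exceptional weights
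\[
F_0=-\tilde u_a\ \text{ for }\ww=(i),\qquad F_0=\frac1{(1+\eps_au_a)(1+\eps_bu_b)D_{ab}}\ \text{ for }\ww=(ij),
\]
and we put $F_0=0$ for all other multiwords.

\begin{lemma}\label{l.formal}
For these $f_a$, the series $\mathcal K(\ww;f)$ equals $F_0+\sum_{\Delta\text{ reduced}}c(\Delta)F_\Delta$, up to a polynomial in $\zeta$.
\end{lemma}

\begin{proof}
Start from a connected diagram. Delete vertices of degree one repeatedly, and then suppress vertices of degree two. Neither step changes $c$. This produces a reduced diagram, with two exceptions: a tree on $(i)$ shrinks to one vertex with one leg, and a tree on $(ij)$ shrinks to an edge joining two tips. Conversely, the original diagram is recovered in exactly one way by subdividing edges and planting trees in corners.

In (G), corners carry $(z-P)^{-1}$. Summing over planted trees replaces this by the solution of $M=(z-P-\tr M)^{-1}$, which is $M_a$. Summing over the subdivisions of an edge gives $1/(1-y_e)$.

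In (W), the corners of each slot are alternately white and black, beginning and ending with white. White corners carry $z^{-1}I_n$ and black corners carry $\Sigma$. The diagrams that occur are those in which every vertex has a single colour, that is, the properly two-coloured graphs with black tips. Summing over trees replaces the corner weights by $\omega^{-1}I_n$ and $\Sigma(1-n\Sigma/\omega)^{-1}=\omega M_a/\sqrt n$, where again $Z(\omega)=z$. Each slot has one more white corner than black ones. We may therefore use $n^{-1/2}I_n$ and $M_a$ instead, at the cost of a factor $\sqrt n/\omega$ per slot. A vertex of degree two now has weight $1$ if white and $y_e$ if black. So the subdivisions of an edge sum to $y_e/(1-y_e)$ if both ends are white, and to $1/(1-y_e)$ otherwise.

Including $\sigma_a$, the leftover factor for slot $a$ is $\tau_a/(1+\eps_au_a)$ in both models. Distribute $\tau_a$ by giving $\tau_a$ to each side and $1/\tau_a$ to each corner of the slot. This gives \eqref{weight}.

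The first exceptional term is $\sigma\tr M=\tau(z-\omega_*)-u$ in (G) and $\sigma n/\omega=1/\eps-\tilde u$ in (W). The second is $F_0-\tau_a\tau_b$ in (G) and $F_0$ in (W).
\end{proof}

\subsection{A uniform bound}

Adding a scalar to $P_i$ changes neither $H_i$ nor $Q_i$, so assume $P_i\ge0$. For $x>0$ put
\[
\Omega_a(x)=\{\zeta:|E_a+\sigma_a\zeta|\ge E_a+\sigma_ax\}.
\]
This exterior of a disc contains the half-plane $\Re\zeta\ge x$. Let $\bar\eps=\max_i\eps_i$.

\begin{lemma}\label{l.bound}
Let $x_a>0$. The series $F_0$ and $F_\Delta$ converge for $\zeta_a\in\Omega_a(x_a)$. There $|D_{ab}|\ge(\psi_a'\psi_b')^{1/2}$ and
\begin{equation}\label{master}
|F_\Delta|\le4^q\prod_a(\psi'_a)^{-1/2}\prod_v\prod_{a\in v}\vartheta_a^{\,1-2/\deg v},\qquad \vartheta^2=\frac{1+\eps u}{u^2\psi'(u)},
\end{equation}
where $\psi_a'$ and $\vartheta_a$ are evaluated at the real point $u=\psi_a^{-1}(x_a)$. If all $x_a\ge x\ge1$, then
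\begin{equation}\label{simple}
\vartheta_a^2\le x_a^{-3/2}+\bar\eps/x_a,\qquad |F_\Delta|\le C^q\bigl(x^{-3/2}+\bar\eps/x\bigr)^{q/2},
\end{equation}
with $C$ absolute.
\end{lemma}

\begin{proof}
The eigenvalues of $M_a$, and $1/\omega$ in (W), are sums over trees. Hence they are series in $1/z$ with nonnegative coefficients. Restricting the height of the trees corresponds to iterating $\omega\mapsto z-(Z(\omega)-\omega)$ from $\omega=z$. The function $Z(\omega)-\omega$ is positive and decreasing. So for real $z>E$ the iterates decrease to the root $\omega>\omega_*$ of $Z(\omega)=z$. The series therefore converge on $\Omega_a(x_a)$, and their moduli are at most their values at $\zeta_a=x_a$.

At the real point, $y_a:=\tr M_a^2=1-\tau_a^2\psi_a'$. Cauchy--Schwarz gives $|y_{ab}|\le\sqrt{y_ay_b}$. Since $1-\sqrt{y_ay_b}\ge\sqrt{(1-y_a)(1-y_b)}$, the bound on $D_{ab}$ follows. Thus each side of an edge costs at most $(\psi_a')^{-1/2}$.

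Bound each vertex of degree $k$ by H\"older's inequality with all exponents $k$, and pass to the real points. Put $\gamma=\sqrt{1+\eps u}\ge1$. By \eqref{Bu}, $B(u)=\gamma^{-2}B[\tilde u]$ and $\sqrt{y_a}\le\gamma_a^{-2}$. Each slot also carries a factor $\gamma_a^{-2}$. Along a slot, every white corner is followed by a black corner, a white edge or the final tip. In each case it can take one factor $\gamma_a^{-1}$ from what follows it, leaving one for each black corner. So every corner costs at most $\|R_a\|_k$, where
\[
R=\gamma^{-1}\bigl(B[\tilde u]\oplus\eps I_n\bigr).
\]
We have $\|R\|\le1/(\gamma\tilde u)=\gamma/u$. By \eqref{Bu},
\[
\psi'\ge\tr\bigl(B^2-B[\tilde u]^2\bigr)\ge\tilde u\tr B[\tilde u]^3,\qquad \psi'\ge(1-\gamma^{-2})\tr B^2=\tilde u\,n\eps^3 .
\]
Hence $\tr R^3\le2\psi'\gamma/u$, and $\tr(R/\sqrt{\psi'})^k\le2\vartheta^{k-2}$ for all $k\ge3$. There are at most $2^q$ colourings, and each slot has one more side than it has corners. This proves \eqref{master}. Now \eqref{simple} follows from \eqref{psi} and \eqref{size}.
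\end{proof}

On $\Re\zeta_a\ge1$ we also have $|F_0|\le3$ for $\ww=(ij)$. The diagonal value of this weight for $i=j$ is $d\tilde u/d\zeta$, so $|F_0|\le C|\zeta|$ for $\ww=(i)$.

Let $\mathcal F$ be the class of functions $f(\zeta)=\int\phi(t)e^{t\zeta}dt$ with real $\phi\in C_c^\infty(0,\infty)$. They decay faster than any power in every left half-plane. If $L_f=\max\operatorname{supp}\phi$, then $\int|f(x+\mathrm iy)|\,dy\le C_fe^{L_fx}$ for $x\ge0$. Write
\[
\langle F,f\rangle=\frac1{(2\pi\mathrm i)^s}\int_{(1+\mathrm i\R)^s}F(\zeta)\prod_af_a(\zeta_a)\,d\zeta .
\]

\begin{proposition}\label{p.exact}
Let $f_a\in\mathcal F$ and $L=\sum_aL_{f_a}$. If $\bar\eps$ is small enough in terms of $L$, then
\begin{equation}\label{exact}
\mathcal K(\ww;f)=\langle F_0,f\rangle+\sum_{\Delta\text{ reduced}}c(\Delta)\langle F_\Delta,f\rangle .
\end{equation}
The absolute values of the terms of excess $q$ sum to at most
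\begin{equation}\label{tail}
s^s\Bigl(\prod_aC_{f_a}\Bigr)\Bigl(Ce^L\bigl(q^{-1/2}+\bar\eps\bigr)^{1/2}\Bigr)^q .
\end{equation}
\end{proposition}

\begin{proof}
For \eqref{tail}, move the contours to $\Re\zeta_a=q$ and use $|c|\le1$, Lemma~\ref{l.count} and \eqref{simple}.

For polynomial $f_a$, Lemma~\ref{l.formal} gives \eqref{exact} as a finite sum, with the terms of excess $q$ integrated over the circles $\partial\Omega_a(q\vee1)$. Apply this to the Taylor polynomials of the given $f_a$, which are $O(e^{L_{f_a}|\zeta|})$ uniformly. On the right, the terms are dominated by \eqref{tail} times $q^s$ times a constant depending on the model. On the left, $\exp(\sum_aL_{f_a}\|H_a\|)$ is integrable. In (W) this holds for $L\bar\eps<1/2$, because $\|\Sigma\|/\sigma\le\eps$. So both sides converge. Finally, open the circles into vertical lines, using the decay of the $f_a$.
\end{proof}

\section{Limits of the expansion}\label{s.lim}

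We now pass to the limit in \eqref{exact} and prove the sufficiency statements of Theorem~\ref{t.main}.

\subsection{Limiting weights and statement}

Call a sequence of models \emph{regular} if all $t_w$ converge and all $d_{ij}$ converge in $[0,\infty]$. Every sequence has a regular subsequence. We use the same symbols for limits. For a regular sequence and $k\ge3$, the limits
\[
V_w(u_1,\dots,u_k)=\lim\tr T_{i_1}[u_1]\cdots T_{i_k}[u_k]
\]
exist locally uniformly for $u_l\ge0$. To see this, approximate $(1+ut)^{-1}$ by polynomials on $[0,1]$ and use H\"older's inequality. The same argument shows that $V_w$ is determined by the $t_{w'}$, where $w'$ is obtained from $w$ by repeating letters. Define
\begin{equation}\label{Dlim}
\begin{split}
D_{ij}(u,v)&=d_{ij}+\lim\tr\bigl(T_iT_j-T_i[u]T_j[v]\bigr)\\
&=d_{ij}+uV_{iij}(0,u,0)+vV_{ijj}(u,0,v).
\end{split}
\end{equation}
Put $\psi_i(u)=\int_0^uD_{ii}(v,v)\,dv$ and $u_a=\psi_a^{-1}(\zeta_a)$. The limiting weights are
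\begin{equation}\label{limweight}
F_\Delta=\prod_vV_v\prod_e\frac1{D_e},\qquad F_0=-u_a\ \text{ for }(i),\qquad F_0=\frac1{D_{ab}}\ \text{ for }(ij).
\end{equation}
Here $V_v$ and $D_e$ take the indices and the values $u_a$ of the corners of $v$ and the sides of $e$, and $1/\infty=0$.

\begin{theorem}\label{t.limit}
A regular sequence converges at the edge, and the $\lambda_k(H_i)$ converge jointly in law in $[-\infty,\infty)$. The functions $u_a$, $V_v$ and $1/D_e$ extend analytically to $\Re\zeta_a>0$. For $f_a\in\mathcal F$, the cumulant $\mathcal K(\ww;f)$ tends to the absolutely convergent series \eqref{exact} with the weights \eqref{limweight}. These limits and the limit law determine each other.
\end{theorem}

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{t.limit}]
\emph{The weights.} Fix real $u_a,u_b>0$, with indices $i,j$. By \eqref{Bu} and $\tr M_i(\omega_i)^2=1$, the product $(1+\eps_iu_a)(1+\eps_ju_b)D_{ab}$ equals
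\[
d_{ij}+\tr\bigl(B_iB_j-B_i[\tilde u_a]B_j[\tilde u_b]\bigr)+n\eps_i\eps_j\bigl(\eps_iu_a+\eps_ju_b+\eps_i\eps_ju_au_b\bigr).
\]
Since $\bar\eps\to0$ and $n\bar\eps^3\le1$, this tends to \eqref{Dlim}. In particular $\psi_i$ and its inverse converge.

For a white edge, $y_e/D_e=1/D_e-\tau_a\tau_b$. The product of $\tau_a\tau_b$ with the weight of an adjacent white vertex is at most $2\sqrt n\,\bar\eps^2\to0$, and all other factors are bounded. So the factors $y_e$ may be dropped from \eqref{weight}. The sum over colourings then factors, and vertex $v$ gets the weight $\tr\prod_{a\in v}(B_a(u_a)\oplus\eps_aI_n)$. This is bounded by $1$ on $\Re\zeta_a>0$ and tends to $V_v$ at real points. By Vitali's theorem and Lemma~\ref{l.bound}, all these functions converge for $\Re\zeta_a>0$. The limits satisfy \eqref{psi}, \eqref{master} and \eqref{simple} with $\eps=0$. Dominated convergence and \eqref{tail} give the limit of $\mathcal K(\ww;f)$.

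\emph{Test functions.} Fix $0<t_1<t_2$ and put $\chi(x)=e^{t_1x}+e^{t_2x}$. By Jensen's inequality $\chi$ is dominated by an element of $\mathcal F$. So each moment of $\tr\chi(H_i)$ is eventually bounded. The space $\chi C_0(\R)$, with norm $\sup|g|/\chi$, contains $C_c(\R)$ as a dense subspace. The $f\in\mathcal F$ with $\operatorname{supp}\phi\subset(t_1,t_2)$ are also dense. Indeed, a measure annihilating them has two-sided Laplace transform zero on $(t_1,t_2)$, and so vanishes. Moreover,
\[
\Bigl|\tr\prod_ag_a(H_a)\Bigr|\le\prod_a\sup(|g_a|/\chi)\,\tr\chi(H_a).
\]
Thus all joint moments of the variables \eqref{obs} converge, and the limits for $C_c$ and for $\mathcal F$ determine each other. Complex conjugates are included, since conjugation reverses the word.

\emph{The moment problem.} Fix $f\in\mathcal F$ with $\phi\ge0$, $\phi\neq0$, and put $f_N(x)=f(x/N)$. Then $L_{f_N}=L_f/N$ and $C_{f_N}=NC_f$. By \eqref{tail} and the bound on $F_0$, the limiting cumulants of $\tr f_N(H_i)$ are at most $CN^2$ at order $1$, and at most $j!(CN)^j$ in modulus at orders $2\le j\le N$. Summing over set partitions bounds the limiting $N$th moment by $(CN)^{2N}$. A given $h\in C_c$, $h\ge0$, satisfies $h\le Cf_N$ for all $N$. So $Y=\sum_i\tr h(H_i)$ obeys a bound of the same form.

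The real and imaginary parts of finitely many variables \eqref{obs} are bounded in modulus by such a $Y$. Add $Y$ to each of them and append $Y$ itself. This gives a nonnegative vector whose limiting $N$th moments are at most $(CN)^{2N}$. The law of a nonnegative vector with such moments is determined by them: the square roots of its coordinates, given independent fair signs, have exponential moments. This proves convergence at the edge.

Finally, $\E\#\{k:\lambda_k(H_i)>x\}\le Ce^{-t_1x}$, so no eigenvalues escape to $+\infty$. Vague convergence of the point processes therefore gives convergence of the ordered eigenvalues.
\end{proof}

Only linked parameters enter the limit. By H\"older's inequality,
\[
\|T_iT_j\|_{3/2}\le\|T_iT_j^{1/2}\|_2\,\|T_j^{1/2}\|_6=t_{iij}^{1/2}.
\]
Hence $t_{ijj}\le t_{iij}^{1/2}$, and linking is symmetric. If $i,j$ are not linked, then $d_{ij}=\infty$ or $t_{iij}=0$. In the first case $1/D_{ij}=0$. In the second, $V_w=0$ whenever $i$ and $j$ are cyclically adjacent in $w$, and $D_{ij}$ is constant. In either case
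\begin{equation}\label{vanish}
\langle F_0,f\rangle=0\text{ for }\ww=(ij),\qquad F_\Delta=0\text{ if some edge has sides with indices }i,j .
\end{equation}
The other weights involve only $t_w$ for linked words and $d_{ij}=t_{iij}/\rho_{ij}-1$ for linked pairs. Passing to regular subsequences, we conclude that (a) and (b) imply convergence, with a limit law that depends only on the limits in (a) and (b).

\subsection{The number of limiting eigenvalues}

Fix $i$ in a regular sequence. All power sums of $T_i$ of order at least $3$ converge. So its ordered eigenvalues, padded with zeros, have limits $b_1\ge b_2\ge\cdots$.

\begin{proposition}\label{p.points}
If exactly $k<\infty$ of the $b_l$ are nonzero and $\sum b_l^3=1$, the limiting point process of $H_i$ has exactly $k$ points. Otherwise it has infinitely many points almost surely. In particular, it is never empty.
\end{proposition}

\begin{proof}
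In the first case the parameters are those of the fixed $k\times k$ model (G) with $P=-Q^{-1}$ and $Q=\operatorname{diag}(b)/\|b\|_2$. The claim then follows from Theorem~\ref{t.limit}.

In general, let $Y_N$ be the sum of $f_N$ over the limiting points. For $\ww=(i)$ and $\ww=(i;i)$ we have $q\ge s$ by parity in \eqref{size}. Since $\vartheta/\sqrt{\psi'}=1/(u\psi')\le1/x$, the bound \eqref{master} gives $|F_\Delta|\le4^qx^{-s-3(q-s)/4}$. Integrating on $\Re\zeta_a=Nq$ shows that
\[
\operatorname{Var}Y_N=O(1),\qquad \E Y_N=\langle-u,f_N\rangle+O(1).
\]

Before the limit, $\sigma\tr M$ in (G) and $\sigma n/\omega$ in (W) are Stieltjes transforms of positive measures [Pastur (1972), Marchenko and Pastur (1967)]. By Lemma~\ref{l.bound}, these measures are supported in $\zeta\le0$. Hence $\tilde u$ and its limit $u$ are Pick functions analytic off $(-\infty,0]$. So there are $\kappa\ge0$ and a positive measure $\mu$ on $(-\infty,0]$ with
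\[
u'(\zeta)=\kappa+\int\frac{\mu(dy)}{(\zeta-y)^2},\qquad \langle-u,f_N\rangle=\int f_N\,d\mu .
\]
If $\mu$ has infinite mass, then $Y_N\to\infty$ in probability, and there are infinitely many points. If $\mu$ is finite, then $u\ge\sqrt\zeta$ forces $\kappa>0$. Then $\psi'(\infty)<\infty$ and $\psi'(\infty)-\psi'(u)=O(u^{-2})$. But
\[
\psi'(u)=2u\Bigl(1-\sum_lb_l^3\Bigr)+\sum_l\Bigl(b_l^2-\frac{b_l^2}{(1+ub_l)^2}\Bigr),
\]
so we are in the first case.
\end{proof}

\section{Recovering the parameters from the laws}\label{s.conv}

Consider two regular sequences with the same limit law, and mark the quantities of the second with a star. We show that they have the same linked pairs, the same $d_{ij}$ for linked pairs, and the same $t_w$ for linked words. Applied to regular subsequences, this completes the proof of Theorem~\ref{t.main}. Theorem~\ref{t.indep} is proved along the way.

All weights in this section are the limiting ones. Unless stated otherwise they are evaluated at $\zeta_a=x$ for all $a$, with $x\to\infty$ real. Put $\theta=x^{-3/4}$. Call a quantity \emph{negligible} if it is $O(e^{-Lx})$ for every $L$.

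\subsection{From the law to the series}

Lemma~\ref{l.bound} does not make $\sum c(\Delta)F_\Delta$ converge pointwise, so we truncate. Since $D_{ij}$ increases with $x$, the limit $\kappa_{ij}=\lim1/D_{ij}$ exists. Put
\[
K(\ww)=\sum_{q(\Delta)\le x}c(\Delta)F_\Delta,
\]
with the additional term $1/D_{ij}-\kappa_{ij}$ when $\ww=(ij)$. Then $K(\ww)\to0$ for each $\ww$.

\begin{lemma}\label{l.series}
For every $L$ there is $C_L$ such that $|K(\ww)-K^*(\ww)|\le C_Ls^se^{-Lx}$ for all $x\ge2$ and all $\ww$ with $s\ge2$. Likewise, if $s\ge2$ and the limit of $\mathcal K(\ww;f)$ is zero for all $f_a\in\mathcal F$, then $K(\ww)$ is negligible.
\end{lemma}

\begin{proof}
Each weight, including $1/D_{ab}-\kappa_{ij}$, is bounded and analytic on $\Re\zeta_a\ge1$. It is therefore the Laplace transform of a distribution supported in $[0,\infty)^s$. Its value on $\bigotimes\phi_a$ is $\langle F,f\rangle$, where now $\phi_a\in C_c^\infty(\R)$. By the proof of \eqref{tail}, the sum of these distributions with coefficients $c(\Delta)$ converges. Let $U$ be the difference of the sums for the two sequences. By Theorem~\ref{t.limit}, $U(\bigotimes\phi_a)=0$ if every $\phi_a$ vanishes near $0$.

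We claim that $t_bU=0$ for each coordinate $t_b$. Multiplying by $t_b$ replaces each weight $F$ by $-\partial_bF$. By Cauchy's estimate these derivatives obey \eqref{simple} for $x\ge2$. They also tend to zero uniformly when any one $\Re\zeta_a\to\infty$. For $F_\Delta$ this follows from \eqref{master}, since every slot has a corner. It also holds for the exceptional term, because $-\partial_bD_{ab}^{-1}=V_{ijj}/(D_{ab}^2D_{bb})$ is the weight of the empty diagram on $(ijj)$, and symmetrically for the other slot.

Suppose inductively that $t_bU$ annihilates $\bigotimes\phi$ whenever $\phi_a,\dots,\phi_s$ vanish near $0$. Fix all factors other than $\phi_a$. What remains is a distribution supported at $0$, hence a finite combination of derivatives of $\delta_0$. Test it on $\phi(t/h)$, putting the $a$th contour at $\max(2q,1/h)$ and the others at $2q\vee2$. By dominated convergence the result tends to $0$ as $h\downarrow0$. As $\phi$ is arbitrary, the distribution is zero. This proves the claim, and so $U=c_0\delta_0$ for a constant $c_0$.

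Push forward under $t\mapsto\sum_at_a$, which restricts Laplace transforms to the diagonal. Test against $e^{-xt}$ times a smooth cutoff that equals $1$ on $[-1/x,3L]$ and vanishes outside $[-2/x,3L+1]$. For the terms with $q\le x$, estimate the effect of the cutoff on the line $\Re\zeta=x/2$. They sum to $K-K^*$, with error at most
\[
C_Ls^sx^2e^{-3Lx/2}\sum_{0\le q\le x}(C\sqrt q\,\theta)^q .
\]
Estimate the terms with $q>x$ on $\Re\zeta=q$. They sum to at most $s^s\sum_{q>x}(C_Lq^{-1/4})^q$. Hence $|K-K^*-c_0|\le C_Ls^se^{-Lx}$, and letting $x\to\infty$ gives $c_0=0$. The last assertion has the same proof with the starred terms omitted.
\end{proof}

\subsection{Linked pairs}

Normalize the weights by setting
\[
R_i=\frac{T_i[u_i]}{\sqrt{D_{ii}}},\qquad \varphi(i_1\cdots i_k)=\tr R_{i_1}\cdots R_{i_k}\ \ (k\ge3),\qquad \eta_{ij}=\frac{\sqrt{D_{ii}D_{jj}}}{D_{ij}},
\]
where traces mean limits along the sequence. Then
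\begin{equation}\label{norm}
F_\Delta=\prod_aD_{aa}^{-1/2}\prod_e\eta_e\prod_v\varphi(v).
\end{equation}
By the proof of Lemma~\ref{l.bound}, $\eta_{ij}\le1$, $\|R_i\|\le\theta$ and $|\varphi(w)|\le2\theta^{|w|-2}$. For linked pairs, $1/3\le D_{ij}\le Cx$ by \eqref{psi} and \eqref{Dlim}.

\begin{lemma}\label{l.link}
If $i,j$ are linked, then $K(i;j)$ and $K(iijj)$ are at least $x^{-C}$ for large $x$, and $K(iijj)/K(i;j)\to\beta\kappa_{ij}/2$.
\end{lemma}

\begin{proof}
Put $\xi_1=\eta_{ij}\varphi(iijj)\ge0$ and $\xi_2=\eta_{ij}^2\varphi(iij)\varphi(ijj)$. Since $T[u]\ge T/(1+u)$, we have $\xi_2\ge x^{-C}$. We claim that
\begin{equation}\label{lead}
\begin{split}
\sqrt{D_{ii}D_{jj}}\,K(i;j)&=(2/\beta)(\xi_1+\xi_2)(1+O(\theta)),\\
D_{ii}D_{jj}\,K(iijj)&=\eta_{ij}(\xi_1+2\xi_2)(1+O(\theta)).
\end{split}
\end{equation}
The main terms come from the smallest excess, $q=2$. On $(i;j)$ these diagrams are cycles with one leg on each side, attached at one vertex or at two, in either relative orientation. On $(iijj)$ they are the three plane trees with four legs.

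For the other diagrams, say that a slot is of the first kind if it is written $i$ and of the second kind if it is written $j$, even when $i=j$. Call an edge \emph{mixed} if its sides are of different kinds. There is at least one mixed edge for $(i;j)$, and there are two mixed legs for $(iijj)$.

Suppose that a vertex of degree $k$ has at least two corners of each kind. It then has two disjoint pairs of adjacent corners of different kinds. Its weight is at most $\theta^{k-4}\|R_iR_j\|_2^2=\theta^{k-4}\varphi(iijj)$.

Suppose instead that there is no such vertex. Follow the side of the second kind from a mixed edge. It eventually reaches a leg that is not mixed. So it passes a vertex with corners of both kinds, at least two of them of the second kind. That vertex has type $ij^{k-1}$ and weight at most $\theta^{k-3}\varphi(ijj)$. By symmetry there is also a vertex of type $i^{k'-1}j$, with the analogous bound. These two vertices carry four ends of mixed edges. So there are at least two mixed edges for $(i;j)$ and three for $(iijj)$.

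In either case the diagram contributes at most $C^q\theta^{q-2}$ times the main term. Summing with Lemma~\ref{l.count} proves \eqref{lead}.

This gives the lower bounds, and also the limit of the ratio if $\kappa_{ij}=0$. If $\kappa_{ij}>0$, it remains to show that $\xi_2=o(\xi_1)$. In this case $D_{ij}$ is bounded, and hence so are $\psi_i'$ and $\psi_j'$. For $v>u$ we have, in the limit along the sequence,
\[
\|T_i[u]-T_i[v]\|_2^2\le\psi_i'(v)-\psi_i'(u),\qquad \|T_i[v]\|_3^3\le\psi_i'(v)/v .
\]
Split the first factor of $\tr T_i[u]R_iR_j$ accordingly and let $v\to\infty$. This gives
\[
\varphi(iij)^2\le3\bigl(\psi_i'(\infty)-\psi_i'(u_i)\bigr)\varphi(iijj)=o(\varphi(iijj)).
\]
The same holds for $\varphi(ijj)$, so $\xi_2=o(\xi_1)$.
\end{proof}

By \eqref{vanish}, $K(i;j)=0$ for pairs that are not linked. Lemmas \ref{l.series} and \ref{l.link} now show that the two sequences have the same linked pairs, and that $\kappa_{ij}=\kappa^*_{ij}$ for those pairs.

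\begin{proof}[Proof of Theorem~\ref{t.indep}]
We may pass to regular subsequences. If $\rho_{ij}\to0$, then by \eqref{vanish} all mixed cumulants of the two point processes vanish. Since the moment problem is determinate, (ii) follows. Also $\E\tr g(H_i)h(H_j)\to0$, which gives (iii) because the trace is nonnegative for $g,h\ge0$. Conversely, by Lemma~\ref{l.series}, (ii) makes $K(i;j)$ negligible and (iii) makes $K(iijj)$ negligible. By Lemma~\ref{l.link}, neither can happen for a linked pair.
\end{proof}

\subsection{Inverting the expansion}

We recover $\varphi$ from $K$ by inclusion and exclusion over chords. From now on all words are linked and all chords join linked indices. By \eqref{vanish}, nothing is lost.

Set $\varphi(w)=0$ for $|w|\le2$ and extend $\varphi$ multiplicatively to multiwords. For any diagram let $\eta^\Delta=c(\Delta)\prod_{\text{chords}}\eta_e$. Define
\[
\Phi(\ww)=\sum\eta^\Delta\varphi(\ww^\Delta),\qquad \bar\Phi(\ww)=\sum(2\theta)^{q(\Delta)},
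\]
both sums being over the reduced $\Delta$ on $\ww$ with $q\le x$. Then $|\Phi|,|\Phi^*|\le\bar\Phi$. The diagrams with one twisted chord show that $\bar\Phi(i)\ge\theta$ and $\bar\Phi(ij)\ge\theta^2$, and these are the correct orders. Call $\ww$ \emph{short} if it is a single word of length at most two. By \eqref{norm},
\begin{equation}\label{KPhi}
\begin{split}
K(\ww)&=\Phi(\ww)\prod_aD_{aa}^{-1/2}\prod_{\text{legs}}\eta_e\quad\text{if $\ww$ is not short},\\
K(ij)+\kappa_{ij}&=D_{ij}^{-1}\bigl(1+\eta_{ij}\Phi(ij)\bigr).
\end{split}
\end{equation}

Fix $L>0$ and a word $w$, and let $N=\lfloor Lx/\log x\rfloor$. Multiplying a negligible quantity by $x^{CN}\le e^{CLx}$ leaves it negligible. Put
\begin{equation}\label{J}
J(w)=\sum_{|\Gamma|\le N}(-1)^{|\Gamma|}\eta^\Gamma\sum_\pi\prod_{\vv\in\pi}\Phi(\vv).
\end{equation}
Here $\Gamma$ runs over all diagrams on $w$, reduced or not, and $\pi$ runs over the partitions of the words of $w^\Gamma$ into blocks $\vv$.

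\begin{lemma}\label{l.inv}
We have $J(w)=\varphi(w)+O(e^{-Lx/10})$.
\end{lemma}

\begin{proof}
A diagram on $w^\Gamma$ is the same as a set of further chords on $w$. The coefficients $c$ multiply under this composition; for $\beta=4$ the exponents add. Expanding each $\Phi(\vv)$ therefore writes $J(w)$ as a sum of $(-1)^{|\Gamma|}\eta^\Delta\varphi(w^\Delta)$ over certain pairs $\Gamma\subset\Delta$, with $\Delta$ a reduced diagram on $w$. Its excess $q$ is the sum of the excesses of the blocks.

By \eqref{size}, every pair with $q\le N/2$ occurs when $x$ is large. The sum over $\Gamma$ cancels unless $\Delta$ is empty, so these pairs contribute exactly $\varphi(w)$.

We bound the other terms by $(2\theta)^q$. For $q\le x$ there are at most $2^{3q/2}$ pairs for each $\Delta$, and Lemma~\ref{l.count} counts the $\Delta$. For $q>x$, apply that lemma to each block instead. There are at most $x^{CN}$ choices of $(\Gamma,\pi)$, the blocks have at most $|w|+2N$ slots in all, and each has excess at most $x$. So there are at most $x^{CN}(Cx)^{q/2}$ terms. Consequently
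\begin{equation}\label{maj}
\sum_{\text{terms with }q\ge q_0}q\,(2\theta)^q\le\sum_{q_0\le q\le x}(C\sqrt q\,\theta)^q+x^{CN}\sum_{q>x}(Cx^{-1/4})^q .
\end{equation}
The last term is negligible. The first sum is $O(\theta^{q_0})$ for fixed $q_0$, and is $O(e^{-Lx/10})$ for $q_0=N/2$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{t.main}]
Taking maxima over indices and linked pairs, put
\[
\delta=\max\Bigl|\frac{D_{ij}}{D^*_{ij}}-1\Bigr|,\qquad \delta_1=\frac{\max|\Phi(i)-\Phi^*(i)|}{\theta},\qquad \delta_2=\frac{\max|\Phi(ij)-\Phi^*(ij)|}{\theta^2}.
\]
Use the second line of \eqref{KPhi}, Lemma~\ref{l.series} and $\kappa_{ij}=\kappa_{ij}^*$. They give first $\delta=O(\theta^2)$, and then
\begin{equation}\label{d0}
\delta\le C\theta^2\delta_2+\text{negligible}.
\end{equation}
In particular $N\delta\to0$. Let $\vv$ be a block that is not short and has $s\le|w|+2N$ slots. The first line of \eqref{KPhi} and Lemma~\ref{l.series} give, uniformly in $\vv$,
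\[
|\Phi(\vv)-\Phi^*(\vv)|\le Cs\delta\,\bar\Phi(\vv)+\text{negligible}.
\]
For a short block of length $k$, the difference is at most $\delta_k\bar\Phi(\vv)$.

Now compare $J(w)$ with $J^*(w)$ by changing the factors in \eqref{J} one at a time. Up to a negligible total, a term of excess $q$ contributes at most $Cq(2\theta)^q(\delta+\delta_1+\delta_2)$ to the difference. Here $\delta_k$ is needed only if the term has a short block of length $k$. By \eqref{maj} and Lemma~\ref{l.inv},
\begin{equation}\label{dphi}
|\varphi(w)-\varphi^*(w)|\le C(\delta+\delta_1+\delta_2)+O(e^{-Lx/10}).
\end{equation}

To control $\delta_1$ and $\delta_2$, take $|w|\le2$. Then $J(w)$ and $J^*(w)$ are $O(e^{-Lx/10})$, and the term $\Gamma=\emptyset$ of $J(w)$ is $\Phi(w)$. Every term has $q\ge|w|$, by parity. If $\Gamma\ne\emptyset$, then $w^\Gamma$ has at least three slots. So a term with a short block of length $k$ has another block as well, and $q\ge k+1$. The cases $|w|=1$ and $|w|=2$ thus give
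\begin{align*}
\theta\delta_1&\le C(\theta\delta+\theta^2\delta_1+\theta^3\delta_2)+O(e^{-Lx/10}),\\
\theta^2\delta_2&\le C(\theta^2\delta+\theta^2\delta_1+\theta^3\delta_2)+O(e^{-Lx/10}).
\end{align*}
With \eqref{d0}, the first inequality bounds $\delta_1$ by $C\theta^2\delta_2$, and the second then bounds $\delta_2$ by $C\theta\delta_2$, both up to $O(x^2e^{-Lx/10})$. As $L$ is arbitrary, $\delta$, $\delta_1$ and $\delta_2$ are negligible. By \eqref{dphi}, so are $V_w-V_w^*$ and $1/D_{ij}-1/D^*_{ij}$.

Let $g(\zeta)$ be one of these differences, with all $\zeta_a=\zeta$. It is bounded and analytic on $\Re\zeta\ge1$. For every $L$, the function $e^{L(\zeta-1)}g(\zeta)$ has exponential type and is bounded on $[1,\infty)$ and on $1+\mathrm i\R$. Apply the Phragm\'en--Lindel\"of principle in the two quadrants and then in the half-plane. It bounds this function by $\sup|g|$, independently of $L$. Hence $g=0$, on all of $\Re\zeta>0$. Letting $\zeta\downarrow0$ gives $t_w=t_w^*$ and $d_{ij}=d_{ij}^*$.
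\end{proof}

\section{Connection with the stochastic Airy operator}\label{s.airy}

It remains to compute the parameters \eqref{param} for the spiked models \eqref{spike}. For a self-adjoint $r\times r$ matrix $W$, let $v$ minimize
\[
\Psi(x)=x^2+\tr(W+x)^{-1}\qquad\text{over }x>-\lambda_{\min}(W).
\]
Put $G=(W+v)^{-1}$ and $\varsigma=(1+\tr G^3)^{1/3}$. The equation for $v$ is $\tr G^2=2v$. Suppose that $W\ge-b$. Then $\|G\|\le\sqrt{2v}$, and $\|G\|\le1/(v-b)$ if $v>b$. Hence
\begin{equation}\label{Gb}
0<v\le b+r^{1/3},\qquad \|G\|\le\frac C{1+v},\qquad 1\le\varsigma\le C,
\end{equation}
where $C$ depends only on $b$.

\begin{lemma}\label{l.spiked}
Let $r=o(m)$ and $W_i\ge-b$. In the units \eqref{units}, the centering $E_i$ is $\Psi_i(v_i)+o(1)$ and the scale $\sigma_i$ is $\varsigma_i+o(1)$. Moreover,
\begin{equation}\label{airyparam}
t_{i_1\cdots i_k}=\frac{\tr G_{i_1}\cdots G_{i_k}+\mathbf 1_{k=3}}{\varsigma_{i_1}\cdots\varsigma_{i_k}}+o(1),\qquad 1+d_{ij}=\Bigl(1+\frac{\|G_i-G_j\|_2^2}{2\varsigma_i\varsigma_j}\Bigr)(1+o(1)).
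\end{equation}
\end{lemma}

\begin{proof}
In (W), let $\alpha=\sqrt p/(\sqrt n+\sqrt p)$, so that $n\alpha^2=p(1-\alpha)^2=m^3$, and put $\omega=n+\sqrt{np}\,(1+x/m)$. In (G), let $\alpha=0$, $p=n$ and $\omega=\sqrt n\,(1+x/m)$. In the units \eqref{units}, the function $Z(\omega)$ becomes
\[
\Psi_m(x)=\frac{x^2}{1+x/m}+\Bigl(1+\frac{\alpha x}m\Bigr)^2\Bigl(\tr(W+x)^{-1}-\frac r{m+x}\Bigr).
\]
At its minimizer $x=v_m$, the scale is $(1+\alpha x/m)\sqrt m\,\tau$, and
\[
\sqrt m\,Q=\Bigl[\Bigl(1+\frac{\alpha x}m\Bigr)(W+x)^{-1}-\frac\alpha m\Bigr]\oplus\frac{1-\alpha}{m+x}I_{p-r}\oplus\frac\alpha mI_n ,
\]
the last block being absent in (G).

By \eqref{Gb}, on a complex disc $|x-v|\le c(1+v)$ with $c$ small we have
\[
|\Psi_m-\Psi|\le C\bigl(|x|^3+r|x|\,\|G\|+r\bigr)/m\le Cr/m .
\]
Cauchy's estimate gives the same bound for $\Psi_m'-\Psi'$ on the disc of half the radius. Since $\Psi''\ge2$ and $\Psi_m$ is convex, $v_m=v+O(r/m)$ and $\Psi_m(v_m)=\Psi(v)+O(r/m)$. Let $Y=\frac{1-\alpha}mI_{p-r}\oplus\frac\alpha mI_n$. Using \eqref{Gb} again,
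\[
\|\sqrt m\,Q-G\oplus Y\|_2\le C\bigl(r/m+r^{1/3}/\sqrt m\bigr)\to0 .
\]
The matrix $Y$ does not depend on $W$, and it satisfies $\|Y\|\to0$ and $\tr Y^3\to1$. All the assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.rank}]
Take any sequence of ranks and matrices $W_i\ge-b$. For each term choose an auxiliary model (G) with the same $r$ and $W_i$. By \eqref{BV} we may take its size so large that its eigenvalue law and that of $(-\Lambda_{k-1}(W_i))$ are at distance $o(1)$, and so large that Lemma~\ref{l.spiked} applies to it.

(i) If $r=o(m)$, the lemma also applies to the given models. Along any subsequence on which these are regular, so are the auxiliary models, with the same limiting parameters. The block $Y$ gives $\sum b_l^3<1$, so by Proposition~\ref{p.points} all limiting eigenvalues are finite. By Theorem~\ref{t.limit}, the normalized eigenvalues of the two sequences have the same joint limit. Their centerings differ by $o(1)$, and their scales are bounded and differ by $o(1)$. This proves (i).

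(ii) Take $W=mI_r$. The matrix model is then unperturbed, so $\mu_1(W)$ converges to a Tracy--Widom variable $\mathrm{TW}_\beta$. Pass to a subsequence with $r/m\to c\in(0,\infty]$. By the auxiliary models and Theorem~\ref{t.main}, $-\Lambda_0(W)-\Psi(v)$ is tight. If $c=\infty$, then $\Psi(v)\ge\min(m^2,r/(2m))\to\infty$. If $c<\infty$, then $v\to0$, $\tr G^3\to0$ and $\Psi(v)\to c$. The limiting parameters are then those of the unperturbed model, so $-\Lambda_0(W)\Rightarrow\mathrm{TW}_\beta+c$. In both cases the two laws stay apart.

For the last assertion, take any model, with matrices $Q_i$ of size $r$. For $h>0$ put
\[
G_i=hQ_i+I_r,\qquad v_i=\tfrac12\tr G_i^2,\qquad W_i=G_i^{-1}-v_i .
\]
Then $v_i$ and $G_i$ are the quantities associated with $W_i$. As $h\to\infty$ we have $\varsigma_i\sim h\tau_i$, so the main terms in \eqref{airyparam} tend to the parameters of the given model. For each term of a sequence that converges at the edge, choose $h$ large and then a large auxiliary model for these $W_i$. The auxiliary sequence has the same limits in (a) and (b). Theorem~\ref{t.main} and \eqref{BV} finish the proof.
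\end{proof}

\begin{remark}
BV point out that setting some eigenvalues of $W$ to $+\infty$ must give the laws of lower rank, although their operator does not make this evident. In \eqref{airyparam} it is immediate, also jointly over $W$: such eigenvalues only add a zero block to $G$.
\end{remark}

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em \itemindent=-1.5em \itemsep=0pt}
\item Baik, J., Ben Arous, G. and P\'ech\'e, S. (2005). Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices. \emph{Ann. Probab.} \textbf{33} 1643--1697.
\item Bao, Z., Cipolloni, G., Erd\H os, L., Henheik, J. and Kolupaiev, O. (2025). Decorrelation transition in the Wigner minor process. arXiv:2503.06549.
\item Bao, Z., Wang, D. and Zhu, Y. (2026). Eigenvector distribution of random matrices under critical finite-rank deformations. arXiv:2605.30779.
\item Bertola, M., Buckingham, R., Lee, S. Y. and Pierce, V. (2012). Spectra of random Hermitian matrices with a small-rank external source: The critical and near-critical regimes. \emph{J. Stat. Phys.} \textbf{146} 475--518.
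\item Bloemendal, A. and Vir\'ag, B. (2016). Limits of spiked random matrices II. \emph{Ann. Probab.} \textbf{44} 2726--2769.
\item Borodin, A. and P\'ech\'e, S. (2008). Airy kernel with two sets of parameters in directed percolation and random matrix theory. \emph{J. Stat. Phys.} \textbf{132} 275--290.
\item Bryc, W. and Pierce, V. (2009). Duality of real and quaternionic random matrices. \emph{Electron. J. Probab.} \textbf{14} 452--476.
\item Bykhovskaya, A., Gorin, V. and Sodin, S. (2025). How weak are weak factors? Uniform inference for signal strength in signal plus noise models. arXiv:2507.18554.
\item Cipolloni, G., Erd\H os, L., Henheik, J. and Kolupaiev, O. (2024). Eigenvector decorrelation for random matrices. arXiv:2410.10718.
\item Dimitrov, E. (2024). Airy wanderer line ensembles. Preprint.
\item El Karoui, N. (2007). Tracy--Widom limit for the largest eigenvalue of a large class of complex sample covariance matrices. \emph{Ann. Probab.} \textbf{35} 663--714.
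\item Feldheim, O. N. and Sodin, S. (2010). A universality result for the smallest eigenvalues of certain sample covariance matrices. \emph{Geom. Funct. Anal.} \textbf{20} 88--123.
\item Johnstone, I. M. (2001). On the distribution of the largest eigenvalue in principal components analysis. \emph{Ann. Statist.} \textbf{29} 295--327.
\item Kontsevich, M. (1992). Intersection theory on the moduli space of curves and the matrix Airy function. \emph{Comm. Math. Phys.} \textbf{147} 1--23.
\item Landon, B. and Stojimirovic, T. (2026). Multilevel limits of spiked random matrix corners processes. arXiv:2608.01531.
\item Lee, J. O. and Schnelli, K. (2015). Edge universality for deformed Wigner matrices. \emph{Rev. Math. Phys.} \textbf{27} 1550018.
\item Lee, J. O. and Schnelli, K. (2016). Tracy--Widom distribution for the largest eigenvalue of real sample covariance matrices with general population. \emph{Ann. Appl. Probab.} \textbf{26} 3786--3839.
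\item Liu, D.-Z. and Zou, G. (2025). Edge universality for inhomogeneous random matrices. arXiv:2508.17838.
\item Marchenko, V. A. and Pastur, L. A. (1967). Distribution of eigenvalues for some sets of random matrices. \emph{Math. USSR-Sb.} \textbf{1} 457--483.
\item Mulase, M. and Waldron, A. (2003). Duality of orthogonal and symplectic matrix integrals and quaternionic Feynman graphs. \emph{Comm. Math. Phys.} \textbf{240} 553--586.
\item Okounkov, A. (2000). Random matrices and random permutations. \emph{Int. Math. Res. Not.} \textbf{2000} 1043--1095.
\item Pastur, L. A. (1972). On the spectrum of random matrices. \emph{Theoret. Math. Phys.} \textbf{10} 67--74.
\item P\'ech\'e, S. (2006). The largest eigenvalue of small rank perturbations of Hermitian random matrices. \emph{Probab. Theory Related Fields} \textbf{134} 127--173.
\item Sodin, S. (2015). A limit theorem at the spectral edge for corners of time-dependent Wigner matrices. \emph{Int. Math. Res. Not.} \textbf{2015} 7575--7607.
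\item Soshnikov, A. (1999). Universality at the edge of the spectrum in Wigner random matrices. \emph{Comm. Math. Phys.} \textbf{207} 697--733.
\end{list}}

\end{document}
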